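\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{MainTheorem}{Theorem}
\newtheorem{MainCorollary}[MainTheorem]{Corollary}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Si}{\mathfrak S}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\KP}{\operatorname{KP}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rep}{\operatorname{Rep}}
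\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{{\mathsf t}}

\begin{document}

\title[Affine type $A$ inside finite type $A$]{KLR algebras of finite type $A$ contain those of affine type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any field, every Khovanov-Lauda-Rouquier algebra of affine type $A$ is Morita equivalent to a subquotient of one of finite type $A$. The resulting embedding of irreducible modules does not depend on the field. It preserves graded adjustment matrices and multiplicities in induction products. In particular, all decomposition numbers of symmetric groups are adjustment numbers of finite type $A$, and those of $GL_k$, in all characteristics, occur in the single type $A_{4k-1}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $R_{\theta,\F}$ be a Khovanov-Lauda-Rouquier (KLR) algebra of finite type $A$ over a field $\F$. Its irreducible modules $L(\pi)_\F$ and proper standard modules $\bar\Delta(\pi)_\F$ are indexed by the set $\KP(\theta)$ of Kostant partitions of $\theta$, see \cite{KR,BKM}. The decomposition numbers $d^\F_{\sigma,\pi}=[\bar\Delta(\sigma)_\F:L(\pi)_\F]_q$ are given by Kazhdan-Lusztig polynomials when $\F=\C$. In general $d^\F=d^\C a^\F$, where the {\em adjustment matrix} $a^\F$ is defined by
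$$
\ch_q L(\sigma)_\C=\sum_{\pi}a^\F_{\sigma,\pi}\,\ch_q L(\pi)_\F .
$$
The wish to understand this matrix motivates the study of extensions and resolutions of standard modules in \cite{KS,BKS}.

Adjustment matrices are defined in the same way in affine type $A_{e-1}^{(1)}$. There the irreducible modules $L(b)_\F$ of the KLR algebra $R^{\rm aff}_{\beta,\F}$ are indexed by a set $B(\beta)$ which does not depend on $\F$. By \cite{BK}, blocks of symmetric groups and of cyclotomic Hecke algebras at roots of unity are quotients of these algebras. So the affine adjustment matrices govern the modular representation theory of symmetric groups.

Finite type is a special case of affine type (take $e$ large), and it has been regarded as a simpler model. Kleshchev and Ram \cite[Conjecture 7.3]{KR} conjectured that $a^\F$ is the identity in finite type. Williamson \cite{W1} disproved this, in a paper which also asks what KLR algebras of Dynkin type mean and raises the hope that they are easier than the affine ones. We show that finite type $A$ contains the whole affine problem.

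\begin{MainTheorem}\label{TA}
Let $e,k\geq2$ and $N:=4k+2e-5$. There are an additive map $\beta\mapsto\theta(\beta)$ from the positive root cone of type $A_{e-1}^{(1)}$ to that of type $A_N$, and injections
$$\pi:B(\beta)\to\KP(\theta(\beta))$$
for all $\beta$ of height at most $k$, such that the following hold over every field $\F$.
\begin{enumerate}
\item[{\rm (i)}] For some idempotent $\varepsilon$, a graded quotient of $\varepsilon R_{\theta(\beta),\F}\,\varepsilon$ is graded Morita equivalent to $R^{\rm aff}_{\beta,\F}$, with $\varepsilon L(\pi(b))_\F$ corresponding to $L(b)_\F$ up to shift.
\item[{\rm (ii)}] $a^\F_{b,c}=a^\F_{\pi(b),\pi(c)}$ for all $b,c\in B(\beta)$.
\item[{\rm (iii)}] If $b_i\in B(\beta_i)$ and $b\in B(\beta)$ with $\beta=\beta_1+\dots+\beta_t$, then the following ungraded multiplicities agree:
$$
[L(b_1)_\F\circ\dots\circ L(b_t)_\F:L(b)_\F]=[L(\pi(b_1))_\F\circ\dots\circ L(\pi(b_t))_\F:L(\pi(b))_\F].
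$$
\end{enumerate}
\end{MainTheorem}

Part (iii) is of interest already for $\F=\C$. It says that multiplicities in parabolic induction for affine Hecke algebras of type $A$ at a root of unity, including all their decomposition numbers, also occur at a generic parameter.

The bound on the height can be replaced with a much weaker condition, see Theorem~\ref{TMain}. As a result, one fixed Dynkin type suffices for all polynomial representations of $GL_k$. Write $\nabla(\lambda)$ and $L(\lambda)$ for the induced and the irreducible $GL_k(\bar\F)$-module of highest weight $\lambda$.

\begin{MainTheorem}\label{TB}
Let $k\geq2$. There is an injection $\lambda\mapsto\pi(\lambda)$ from the partitions with at most $k$ parts to the Kostant partitions of type $A_{4k-1}$, with the weight of $\pi(\lambda)$ proportional to $|\lambda|$, such that over every field $\F$
\begin{align*}
[\nabla(\lambda):L(\mu)]&=a^\F_{\pi(\lambda),\pi(\mu)},\\
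[L(\lambda)\otimes L(\mu):L(\nu)]&=[L(\pi(\lambda))_\F\circ L(\pi(\mu))_\F:L(\pi(\nu))_\F].
\end{align*}
\end{MainTheorem}

Thus a description of the adjustment matrices of type $A_{4k-1}$ would include the irreducible characters of $GL_k$ in every characteristic. Let $\lambda^\tr$ denote the transposed partition. By \cite{Ja}, if $\operatorname{char}\F=p$ and $\lambda,\mu$ are partitions of $n\leq k$ with $\mu$ being $p$-regular, then the decomposition numbers of $\Si_n$ are
$$[S^\lambda:D^\mu]=a^\F_{\pi(\lambda^\tr),\pi(\mu^\tr)}.$$

There is also a consequence for Hecke categories. Let ${}^pm_{y,w}$ be the coefficient of the Kazhdan-Lusztig basis element of $y$ in the $p$-canonical basis element of $w$.

\begin{MainCorollary}\label{CC}
Every finite subset $\Omega$ of an affine Weyl group of type $A$ has an injection $w\mapsto w^\sharp$ into a finite symmetric group such that ${}^pm_{y,w}={}^pm_{y^\sharp,w^\sharp}$ for all $y,w\in\Omega$ and all primes $p$.
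\end{MainCorollary}

The known transfers go in the opposite direction: for example, \cite{W2} carries torsion from finite flag varieties to symmetric groups. The closest earlier results in our direction concern particular singularities. These are the Kashiwara-Saito singularity \cite{KaSa} used in \cite{W1}, and its generalizations by Polo (see \cite{W1}) and McNamara \cite{Mc}, who also refers to work with Williamson. McNamara's varieties consist of representations of parallel paths of length two with zero composition. Our construction uses two parallel paths of arbitrary length. Baumann \cite{Ba} related the canonical bases of types $A_5$ and $D_4$ to the quiver with one loop. We do not know whether other Kac-Moody types embed into finite type $A$, and we do not claim that our $N$ is optimal.

Here is an outline of the paper and of the argument. Section~\ref{SPrelim} expresses the numbers in Theorem~\ref{TA} through parity sheaves. The embedding is constructed in Section~\ref{SEmb} in three steps. First we subdivide the cycle, following Maksimau \cite{M2}. Next we use the fact that a KLR algebra does not depend on the orientation, and orient the long cycle as two parallel paths. The sheaves we need are then supported on the variety $Y$ of representations for which both paths have zero composition. Finally, we identify $Y$ with a transversal slice to a union of orbits of finite type $A$, in the spirit of Zelevinsky's embedding \cite{Ze} and its extension \cite{KiR}. The theorems are proved in \S\ref{SSProofs}, assuming two propositions which are verified in Sections~\ref{SSlice} and~\ref{SEven}.

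\section{Preliminaries}\label{SPrelim}

\subsection{Basic notation}
Varieties and quiver representations are over $\C$. Sheaves and KLR algebras have coefficients in a field $\F$, which we often drop from the notation.

For a quiver $\Gamma$ with vertex set $I$ and $\alpha\in\Z_{\geq0}I$, let $\Rep(\Gamma,\alpha)$ be the space of representations of dimension vector $\alpha$, with its base change group $G_\alpha$. For $e\geq1$, let $C_e$ be the oriented cycle with $e$ vertices. A representation is {\em thin} if it has dimension at most one at each vertex.

A {\em word} is an expression $\bj=j_1^{(n_1)}\cdots j_m^{(n_m)}$ with $j_t\in I$ and $n_t\geq0$. It is {\em ordinary} if all $n_t=1$.

\subsection{KLR algebras}
Let $\Gamma$ have no loops, and let $h_{ij}$ be the number of arrows $i\to j$. Let $R_\alpha$ be the KLR algebra \cite{KL,Ro} with parameters $Q_{ij}(u,v)=(v-u)^{h_{ij}}(u-v)^{h_{ji}}$ for $i\neq j$. A change of orientation only rescales some generators by signs, so $R_\alpha$ depends only on the underlying graph. Each word $\bj$ of weight $\alpha$ gives a divided power idempotent $1_\bj\in R_\alpha$.

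The self-dual irreducible graded modules $L(b)_\F$ are indexed by the elements $b\in B(\alpha)$ of weight $\alpha$ of the crystal $B(\infty)$ \cite{LV}. Let $P(b)_\F$ be their projective covers. The characters of the $L(b)_\F$ are linearly independent, also at $q=1$, and the character of an induction product is the shuffle product of characters \cite{KL}.

The classes $[R_\alpha1_\bj]$ span the Grothendieck group of projectives over $\Q(q)$, and the relations among them do not depend on $\F$ \cite[Theorem 1.1]{KL}. We use this to identify these spaces for all $\F$. The definition of the adjustment matrix is then equivalent to
$$
[P(c)_\F]=\sum_b a^\F_{b,c}\,[P(b)_\C].
$$
Order $B(\alpha)$ lexicographically by string parameters. The word $\bj$ given by the string of $b$ satisfies $\dim1_\bj L(b)_\F=1$ and $1_\bj L(c)_\F=0$ for $c<b$, over every $\F$ (cf.\ \cite[\S3.2]{KL}). Hence $a^\F$ is unitriangular, and in particular
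\begin{equation}\label{EDiag}
a^\F_{b,b}=1 .
\end{equation}

\subsection{Lusztig sheaves}
A {\em flag of type} $\bj=j_1^{(n_1)}\cdots j_m^{(n_m)}$ in a representation $M$ is a chain of subrepresentations $M=M^0\supseteq\dots\supseteq M^m=0$ such that $M^{t-1}/M^t$ has dimension vector $n_tj_t$. The variety $\tilde E_\bj$ of representations with such a flag is smooth, irreducible, and projective over $\Rep(\Gamma,\alpha)$. Let $\cL_\bj$ be the direct image of its constant sheaf.

By \cite[Theorem 2.5]{M1}, which extends \cite{VV,Ro} to arbitrary coefficients,
$$
R_\alpha\cong\Ext^\bullet_{G_\alpha}\Big(\bigoplus_{\bj\ \rm ordinary}\cL_\bj[\dim\tilde E_\bj]\Big),
$$
and the Ext groups between the unshifted $\cL_\bj$ vanish in odd degrees. Therefore the indecomposable summands of the $\cL_\bj$ are, up to shift, self-dual complexes $\cE(b)$ corresponding to the $P(b)$. The total multiplicity of $\cE(b)$ in $\cL_\bj$ is $\dim1_\bj L(b)$. We say that $b$ {\em occurs} in $\bj$ if this number is nonzero.

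\subsection{Parity sheaves}\label{SSParity}
Let a connected group $G$ act on a variety $Y$ with finitely many orbits. We always assume that the stabilizers are extensions of products of general linear groups by unipotent groups, as is the case for quiver representations.

By \cite[Theorem 2.12]{JMW}, each orbit $O$ carries at most one indecomposable equivariant parity complex $E(O)_\F$ which is supported on $\bar O$ and extends $\F_O[\dim O]$. Every parity complex is a direct sum of shifts of these {\em parity sheaves}. For a parity complex $E$, let $\ch_qE$ be the function on orbits with value $\sum_i\dim H^{-\dim O-i}(E_y)\,q^i$ at $O\ni y$.

Suppose that all $E(O)_\F$ exist. Let $\chi_O(y)$ be the total dimension of the stalk of $E(O)_\F$ at $y$. Define a matrix $a^Y$, unitriangular for the closure order, by
$$
\ch_qE(O)_\F=\sum_{O'}a^Y_{O',O}\,\ch_qE(O')_\C .
$$

\begin{Lemma}\label{LSmooth}
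Let $f:[Y/G]\to[Z/H]$ be a smooth morphism of pure relative dimension between quotient stacks of this kind. Suppose that $f$ is injective on orbits, that all parity sheaves exist on $Z$, and that the maps
$$H^\bullet(B\operatorname{Stab}_Hf(y))\to H^\bullet(B\operatorname{Stab}_Gy)\qquad(y\in Y)$$
are surjective. Then $f^*$ is surjective on Ext groups between parity complexes, and $f^*E(f(O))\cong E(O)$ up to a shift independent of $O$. Moreover, $\chi_O(y)=\chi_{f(O)}(f(y))$ and $a^Y_{O',O}=a^Z_{f(O'),f(O)}$.
\end{Lemma}

\begin{proof}
Since $f$ is smooth, $f^*$ commutes with $*$- and $!$-restriction to orbits, so it preserves parity. For parity complexes $E,E'$, the space $\Ext^\bullet(E,E')$ has a filtration with subquotients $\Ext^\bullet(i_O^*E,i_O^!E')$, one for each orbit \cite[Proposition 2.6]{JMW}. The map $f^*$ respects these filtrations. The complexes $i_O^*E$ and $i_O^!E'$ are sums of shifted constant sheaves, so $f^*$ is surjective on the subquotients by assumption. Hence it is surjective.

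A nonzero quotient of a local ring is local, so $f^*E(f(O))$ is indecomposable. The image of $f$ is open, so $f^*$ kills the other parity sheaves. The remaining claims follow.
\end{proof}

The lemma applies in particular to open inclusions. Its conclusions are evident for closed inclusions.

\subsection{Families}
A {\em family} $Y$ for $\Gamma$ is a collection of locally closed subsets $Y_\alpha\subseteq\Rep(\Gamma,\alpha)$, each a finite union of orbits, which is closed under direct sums. Suppose that all parity sheaves exist on $Y$. Let $\cK(Y)$ be the ring with $\Z$-basis $\delta_M$, indexed by the isomorphism classes in $Y$, and with product $\delta_M\delta_{M'}=\delta_{M\oplus M'}$. Define a second basis $\ell_O$, which depends on $\F$, by
$$
\delta_M=\sum_O\chi_O(M)\,\ell_O .
$$

Let $Y,Y'$ be families for quivers $\Gamma,\Gamma'$. An {\em immersion} $\Phi:Y\to Y'$ consists of:
\begin{itemize}
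\item an injective additive map $\alpha\mapsto\alpha'$ of dimension vectors;
\item an open subfamily $\cS\subseteq Y'$ and a closed subfamily $Z\subseteq\cS$, both empty in dimension vectors not of the form $\alpha'$, such that $M,M'\in\cS$ and $M\oplus M'\in Z$ imply $M,M'\in Z$;
\item morphisms $\Phi:[Y_\alpha/G_\alpha]\to[Z_{\alpha'}/G_{\alpha'}]$ as in Lemma~\ref{LSmooth}, which are bijective on orbits and commute with direct sums.
\end{itemize}

\begin{Lemma}\label{LRing}
For an immersion $\Phi$, the coefficient of $\ell_O$ in $\ell_{O_1}\cdots\ell_{O_t}$ equals the coefficient of $\ell_{\Phi(O)}$ in $\ell_{\Phi(O_1)}\cdots\ell_{\Phi(O_t)}$.
\end{Lemma}

\begin{proof}
If $\chi_O(M)\neq0$ then $M\in\bar O$. So for any open union of orbits, the corresponding elements $\delta_M$ and the corresponding elements $\ell_O$ span the same subgroup. It follows that $\cK(\cS)$ is a subring of $\cK(Y')$, and that the orbits in $\cS\setminus Z$ span an ideal of $\cK(\cS)$ with quotient $\cK(Z)$, compatibly with both bases. By Lemma~\ref{LSmooth}, $\Phi$ induces an isomorphism $\cK(Y)\cong\cK(Z)$ which preserves both bases.
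\end{proof}

\subsection{Even families}
Let $\Gamma$ have no loops, and let $Y$ be a closed family which is also closed under direct summands. Call $\bj$ a {\em $Y$-word} if $\cL_\bj$ is supported on $Y$. We say that $Y$ is {\em even} if:
\begin{enumerate}
\item[(E1)] for each $Y$-word $\bj$, the fibres of $\tilde E_\bj\to\Rep(\Gamma,\alpha)$ have no odd cohomology, and their Betti numbers do not depend on $\F$;
\item[(E2)] all parity sheaves exist on $Y$;
\item[(E3)] either every word is a $Y$-word, or every orbit closure in $Y$ is the support of some $\cL_\bj$.
\end{enumerate}

\begin{Proposition}\label{PDict}
Let $Y$ be even. There are a set $Y^\flat$ of orbits and an injection $O\mapsto b(O)$ from $Y^\flat$ to $B(\infty)$, both independent of $\F$, such that for orbits in $Y^\flat$:
\begin{enumerate}
\item[{\rm (i)}] $E(O)\cong\cE(b(O))$, and the $b(O)$ are exactly the elements which occur in $Y$-words;
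\item[{\rm (ii)}] $a^\F_{b(O'),b(O)}=a^Y_{O',O}$;
\item[{\rm (iii)}] $[L(b(O_1))\circ\dots\circ L(b(O_t)):L(b(O))]$ is the coefficient of $\ell_O$ in $\ell_{O_1}\cdots\ell_{O_t}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By (E1) and self-duality, $\cL_\bj$ is an even complex for each $Y$-word $\bj$. So if $b$ occurs in a $Y$-word over $\F$, then $\cE(b)=E(O)_\F$ for some $O$. Write $b=b_\F(O)$, and let $Y^\flat_\F$ be the set of orbits so obtained.

Fix $\alpha$, and let $\mathcal U$ be the $\Q(q)$-span of the classes $[R_\alpha1_\bj]$ of the $Y$-words. By (E3), using induction on the closure order in the second case, the classes $[P(b_\F(O))_\F]$ form a basis of $\mathcal U$. Thus $\ch_q$ defines an injective linear map on $\mathcal U$, and by (E1) this map does not depend on $\F$.

Refine the closure order to a total order. Then $Y^\flat_\F$ is the set of leading orbits of the nonzero elements of $\ch_q\mathcal U$. So $Y^\flat:=Y^\flat_\F$ does not depend on $\F$, and
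$$
[P(b_\F(O))_\F]=\sum_{O'\in Y^\flat,\ O'\subseteq\bar O}a^Y_{O',O}\,[P(b_\C(O'))_\C].
$$
By (\ref{EDiag}), $b_\F(O)=b_\C(O')$ for some $O'\subseteq\bar O$. Since $b_\F$ is injective, induction on $O$ gives $O'=O$. This proves (i) and (ii).

Let $K$ be the ungraded Grothendieck ring of finite dimensional graded modules over the algebras $R_\alpha$. Let $J$ be the span of the $[L(b)]$ with $b\notin b(Y^\flat)$. Suppose that a shuffle of ordinary words $\bj',\bj''$ is a $Y$-word. Taking direct sums of representations with flags, we see that $\bj'$ and $\bj''$ are $Y$-words. So $J$ is an ideal.

Let $\chi_b(M)$ be the Euler characteristic of the stalk at $M$ of a shift of $\cE(b)$ which is a summand of some $\cL_\bj$. The parity of this shift is well defined, because odd Ext groups vanish. Put
$$\Delta_M:=\sum_b\chi_b(M)[L(b)]\in K.$$
The multiplicity of an ordinary word $\bj$ in $\Delta_M$ is the Euler characteristic of the variety of flags of type $\bj$ in $M$. Taking the fixed points of the torus which scales $M'$, we see that the character of $\Delta_{M\oplus M'}$ is the shuffle product of the characters of $\Delta_M$ and $\Delta_{M'}$. So $\delta_M\mapsto\Delta_M$ is a ring homomorphism $\cK(Y)\to K/J$. Since $\chi_{b(O)}=\chi_O$, it sends $\ell_O$ to $[L(b(O))]$ if $O\in Y^\flat$, and to $0$ otherwise. This proves (iii).
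\end{proof}

Let $B_0$ be a subset of the crystal of $\Gamma$. Let $b\mapsto b'$ be an injection of $B_0$ into the crystal of $\Gamma'$ which lies over an injective additive map of weights. We call it {\em faithful} if the following hold over every field:
\begin{enumerate}
\item[(F1)] for each $\alpha$, the graded endomorphism algebra of $\bigoplus_bP(b')$ surjects onto that of $\bigoplus_bP(b)$, where $b$ runs over $B_0\cap B(\alpha)$, compatibly with the projections onto the summands;
\item[(F2)] $a^\F_{b,c}=a^\F_{b',c'}$;
\item[(F3)] $[L(b_1)\circ\dots\circ L(b_t):L(b)]=[L(b'_1)\circ\dots\circ L(b'_t):L(b')]$.
\end{enumerate}
Restrictions and compositions of faithful maps are faithful. Lemmas~\ref{LSmooth} and~\ref{LRing} and Proposition~\ref{PDict} give:

\begin{Lemma}\label{LFaithful}
Let $\Phi:Y\to Y'$ be an immersion of even families with $\Phi(Y^\flat)\subseteq (Y')^\flat$. Then $b(O)\mapsto b(\Phi(O))$ is faithful on $b(Y^\flat)$.
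\end{Lemma}

\section{The embedding}\label{SEmb}

\subsection{Two parallel paths}\label{SSPaths}
Let $r,s\geq1$. Let $Q=Q_{r,s}$ be the quiver consisting of two directed paths, with $r+1$ and $s+1$ arrows, which have a common source and a common sink and are otherwise disjoint. It has $n:=r+s+2$ vertices. We write a representation $M$ of $Q$ as
$$
U\to W_1\to\dots\to W_r\to V,\qquad U\to W'_1\to\dots\to W'_s\to V.
$$
Put $W:=\bigoplus_iW_i$, $W':=\bigoplus_jW'_j$ and $H:=U\oplus W\oplus W'\oplus V$. Let $A\in\End(H)$ be the sum of the maps along the first path, and $A'$ the sum of those along the second. Then $AA'=A'A=0$. Define
$$
Y:=\{M\mid A^{r+1}=0=(A')^{s+1}\}.
$$

These are the modules over a string algebra. A walk in $Q$ which joins the source and the sink contains one of the two full paths, so there are no bands. By the classification in \cite{BR}, the indecomposables in $Y$ are therefore the thin modules, with identity maps, supported on those arcs of the cycle which do not contain both the source and the sink. We say that an indecomposable has {\em type $U$}, {\em type $V$} or {\em type $W$} according as its support contains the source, the sink, or neither. In particular, $Y$ is a family.

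The next result is verified in Section~\ref{SEven}.

\begin{Proposition}\label{PEven}
The following families are even:
\begin{enumerate}
\item[{\rm (i)}] all representations of the quiver $1\to2\to\dots\to N$;
\item[{\rm (ii)}] the family $Y$;
\item[{\rm (iii)}] the family $\Nil(C_e)$ of nilpotent representations of $C_e$, for $e\geq2$.
\end{enumerate}
In cases {\rm (i)} and {\rm (ii)}, the set denoted by $\flat$ consists of all orbits.
\end{Proposition}

In case (i), the orbits $O_\pi$ are indexed by Kostant partitions, and $L(b(O_\pi))=L(\pi)$ for the lexicographic order used in \cite{BKS}. Indeed, for $M\in O_\sigma$, the element $\Delta_M$ in the proof of Proposition~\ref{PDict} is a product of one-dimensional segment modules, so it equals $[\bar\Delta(\sigma)]$. Hence $L(\sigma)=L(b(O_\pi))$ for some $\pi$ with $O_\sigma\subseteq\bar O_\pi$, and induction gives $\pi=\sigma$.

In case (iii), $\Nil(C_e)^\flat$ consists of the aperiodic orbits \cite[\S15]{Lu2}. These are the orbits of the $M$ such that, for each length, some vertex is not the top of an indecomposable summand of $M$ of that length.

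\subsection{The functor $\Phi$}
Let $G_i$ and $F_i$ be the sums of the first $i$ spaces in the lists
$$
U,W_1,\dots,W_r,W'_1,\dots,W'_s,V\qquad\text{and}\qquad U,W'_1,\dots,W'_s,W_1,\dots,W_r,V,
$$
respectively. For $g\in GL(H)$, consider the representation
$$
M(g):=\big(G_1\hookrightarrow\dots\hookrightarrow G_n=H\twoheadrightarrow H/gF_1\twoheadrightarrow\dots\twoheadrightarrow H/gF_{n-1}\big)
$$
of the equioriented quiver of type $A_{2n-1}$. For $M\in Y$, put
$$
g_M:=(1-A)^{-1}(1-A'),\qquad \Phi(M):=M(g_M).
$$
Then $\Phi$ is an additive functor. The dimension vector of $\Phi(M)$ is an injective additive function of that of $M$. The next result is verified in Section~\ref{SSlice}.

\begin{Proposition}\label{PSlice}
The functor $\Phi$ is an immersion of $Y$ into the family of all representations of the equioriented quiver of type $A_{2n-1}$.
\end{Proposition}

\subsection{Subdivision}\label{SSSub}
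Let $e\geq1$ and let $i$ be a vertex of $C_e$. Replace $i$ with an arrow $i'\to i''$ to get $C_{e+1}$. For $M\in\Nil(C_e)$, let $\tilde M$ be the representation obtained by placing the identity map of $M_i$ on the new arrow. Then $M\mapsto\tilde M$ identifies the stack $\Nil(C_e)$ with the open substack of $\Nil(C_{e+1})$ on which the new arrow is invertible. So it is an immersion.

For a word $\bj$, let $\tilde\bj$ be obtained by the substitution $i^{(m)}\mapsto (i')^{(m)}(i'')^{(m)}$. The following lemma is a geometric form of the subdivision theorem of \cite{M2}.

\begin{Lemma}\label{LSub}
Let $e\geq2$. There is a faithful map $b\mapsto\tilde b$ from the crystal of $C_e$ to that of $C_{e+1}$ such that, if $b$ occurs in $\bj$, then $\tilde b$ occurs in $\tilde\bj$.
\end{Lemma}

\begin{proof}
Consider a flag of type $\tilde\bj$ in $\tilde M$. A term of this flag which has equal dimensions at $i'$ and $i''$ is of the form $\tilde M'$ for a subrepresentation $M'\subseteq M$. The terms lying between the letters $(i')^{(m)}$ and $(i'')^{(m)}$ are determined by their two neighbors. So flags of type $\tilde\bj$ in $\tilde M$ correspond to flags of type $\bj$ in $M$, and $\cL_{\tilde\bj}$ restricts to $\cL_\bj$. Thus, if $E(O)$ is a summand of $\cL_\bj$ up to shift, then $E(\tilde O)$ is a summand of $\cL_{\tilde\bj}$ up to shift. Now apply Lemma~\ref{LFaithful}.
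\end{proof}

The statement of the lemma involves only the underlying graphs, and a cycle has two cyclic orientations. So, in subdividing a vertex $i$, we may freely choose which of its two edges is inherited by $i'$. We will make opposite choices at two vertices of the same cycle.

\subsection{Words with few rounds}
Fix $e,k\geq2$, and number the vertices of the cycle consecutively by $0,1,\dots,e-1$. A {\em round} is a word $0^{(n_0)}1^{(n_1)}\cdots(e-1)^{(n_{e-1})}$ with all $n_i\geq0$. Let $B^{(k)}$ be the set of crystal elements of type $A_{e-1}^{(1)}$ which occur over $\C$ in a concatenation of $k$ rounds.

\begin{Theorem}\label{TMain}
There is a faithful map from $B^{(k)}$ to the crystal of type $A_{4k+2e-5}$.
\end{Theorem}

\begin{proof}
Apply Lemma~\ref{LSub} $2(k-1)$ times, replacing the vertex $0$ with a path $x_1,\dots,x_k$ and the vertex $e-1$ with a path $z_1,\dots,z_k$. Make the choices so that a round becomes
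\begin{equation}\label{ERound}
x_1^{(n_0)}\cdots x_k^{(n_0)}\;1^{(n_1)}\cdots(e-2)^{(n_{e-2})}\;z_1^{(n_{e-1})}\cdots z_k^{(n_{e-1})},
\end{equation}
and so that the new cycle is the underlying graph of the quiver with the two paths
$$
z_k\to\dots\to z_1\to(e-2)\to\dots\to1\to x_1,\qquad z_k\to x_k\to\dots\to x_1 .
$$
(If $e=2$, then $z_1$ is joined directly to $x_1$.) This quiver is $Q_{r,s}$ with $r=k+e-3$ and $s=k-1$. We obtain a faithful map $b\mapsto\hat b$ into the crystal of $Q$. If $b\in B^{(k)}$, then $\hat b$ occurs in a concatenation $\hat\bj$ of $k$ words of the form (\ref{ERound}).

In (\ref{ERound}), the head of every arrow of $Q$ precedes its tail. So a representation with a flag of type (\ref{ERound}) has all its maps equal to zero. Hence a representation with a flag of type $\hat\bj$ has a filtration of length $k$ which every arrow lowers strictly. Both paths have at least $k$ arrows, so the representation lies in $Y$. Thus $\hat\bj$ is a $Y$-word, and $\hat b\in b(Y^\flat)$ by Proposition~\ref{PDict}(i).

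By Propositions~\ref{PEven} and~\ref{PSlice} and Lemma~\ref{LFaithful}, there is a faithful map from $b(Y^\flat)$ to the crystal of type $A_{2n-1}$, where $n=2k+e-2$. Compose the two maps.
\end{proof}

\subsection{Proofs of the main results, assuming Propositions~\ref{PEven} and~\ref{PSlice}}\label{SSProofs}

\begin{proof}[Proof of Theorem~\ref{TA}]
An ordinary word with at most $k$ letters is a concatenation of $k$ rounds. So $B(\beta)\subseteq B^{(k)}$ if $\beta$ has height at most $k$. Let $\pi$ be the map of Theorem~\ref{TMain}. Parts (ii) and (iii) are (F2) and (F3). Part (i) follows from (F1), where $\varepsilon$ is a sum of orthogonal primitive idempotents, one for each $P(\pi(b))$. Here we use that $\bigoplus_{b\in B(\beta)}P(b)$ is a projective generator for $R^{\rm aff}_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TB}]
The family $\Nil(C_1)$ consists of the nilpotent cones of the general linear groups. Let $O_\lambda$ be the orbit of Jordan type $\lambda^\tr$. The parity sheaf $E(O_\lambda)$ corresponds to the indecomposable tilting module $T(\lambda^\tr)$ of a general linear group of large rank, see \cite[\S4.3]{JMW} and \cite{JMW2,Ma}. This means that
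$$
a^{\Nil(C_1)}_{O_\lambda,O_\mu}=(T(\mu^\tr):\nabla(\lambda^\tr)),\qquad \chi_{O_\mu}(O_\lambda)=\dim T(\mu^\tr)_{\lambda^\tr}.
$$
By Donkin's reciprocity \cite{Do}, these two numbers equal $[\nabla(\lambda):L(\mu)]$ and the multiplicity of $L(\mu)$ in the tensor product of the exterior powers given by the parts of $\lambda^\tr$, respectively. So the isomorphism from $\cK(\Nil(C_1))$ to the ring of symmetric functions which sends $\delta_{O_\lambda}$ to the product of elementary symmetric functions $e_{\lambda^\tr}$ sends $\ell_{O_\mu}$ to the character of $L(\mu)$. For partitions with at most $k$ parts, decomposition numbers and tensor product multiplicities are the same for $GL_k$ as in large rank.

Apply the immersion $\Nil(C_1)\to\Nil(C_2)$ of \S\ref{SSSub}, with $i'=0$ and $i''=1$. For $\lambda=(\lambda_1,\dots,\lambda_k)$, let
$$\bj=0^{(\lambda_1)}1^{(\lambda_1)}\cdots0^{(\lambda_k)}1^{(\lambda_k)}.$$
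A flag of type $\bj$ in $\tilde M$ is a partial flag with steps $\lambda_1,\dots,\lambda_k$ which the nilpotent operator of $M$ lowers strictly. So the restriction of $\cL_\bj$ to $\Nil(C_1)$ has support $\bar O_\lambda$. Hence $E(\tilde O_\lambda)$ is a summand of $\cL_\bj$ up to shift, and $b(\tilde O_\lambda)\in B^{(k)}$.

Let $\pi(\lambda)$ be the image of $b(\tilde O_\lambda)$ under the map of Theorem~\ref{TMain} with $e=2$. Both identities follow from Lemmas~\ref{LSmooth} and~\ref{LRing}, Proposition~\ref{PDict}, (F2) and (F3).
\end{proof}

\begin{Example}
Let $k=2$, so that $Q$ is a square, and take all four spaces to be two-dimensional. For $\lambda=(2)$, the sheaf $\cL_{\hat\bj}$ is supported at the origin. For $\lambda=(1,1)$, its support consists of the quadruples of matrices of rank at most one with zero composition along both paths. This is the Kashiwara-Saito singularity. The example of \cite{W1} thus reflects the fact that $[\nabla(2):L(1,1)]=1$ in characteristic $2$.
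\end{Example}

\begin{proof}[Proof of Corollary~\ref{CC}]
We use Lusztig's description \cite[\S11]{Lu1} of affine Schubert varieties. Let $P$ be the sum of the indecomposable projective modules over the completed path algebra of $C_e$. Then $\Aut P$ is an Iwahori subgroup of $GL_e(\C((t)))$. The submodules $L\subseteq\operatorname{rad}P$ for which $P/L$ has dimension $m$ at every vertex form a closed union of Schubert cells in the affine flag variety. For suitable $m$, it contains the translates by a power of $t$ of all the cells indexed by $\Omega$.

The map $L\mapsto P/L$ is a smooth morphism from the quotient of this union by $\Aut P$ onto a locally closed substack of $\Nil(C_e)$, and it is bijective on orbits. The stabilizers on both sides have the same reductive quotient, which is a torus of rank $e$. By Lemma~\ref{LSmooth}, the ${}^pm_{y,w}$ are entries of $a^{\Nil(C_e)}$.

The representations $\tilde M$ are aperiodic, since no summand has top $i''$. So by Lemma~\ref{LSmooth} and Proposition~\ref{PDict}, these entries are adjustment numbers of type $A_e^{(1)}$. By Theorem~\ref{TA}, they are adjustment numbers for orbits of the form $\Phi(O)$. Such orbits correspond to orbits of a parabolic subgroup on a partial flag variety, see \S\ref{SSSlice}. Pulling back to the complete flag variety turns their parity sheaves into those of the longest elements of the corresponding double cosets \cite[\S4.1]{JMW}. Take these elements as the $w^\sharp$.
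\end{proof}

\section{Verification that $\Phi$ is an immersion}\label{SSlice}
In this section we prove Proposition~\ref{PSlice}. We fix the spaces $U,W_i,W'_j,V$, and let $G$ be the product of their general linear groups. Let $\theta$ be the dimension vector of $M(1)$, and put $E:=\Rep(A_{2n-1},\theta)$.

\subsection{A transversal slice}\label{SSSlice}
Let $\cN\subseteq GL(H)$ be the group of block unitriangular matrices whose off-diagonal block from a vertex $c$ to a vertex $c'$ is zero unless $Q$ has a directed path from $c$ to $c'$. We call the block $U\to V$ the {\em corner}. Note that $g_M\in\cN$.

\begin{Lemma}\label{LTrans}
The map $g\mapsto M(g)$ defines a smooth morphism $[\cN/G]\to[E/G_\theta]$.
\end{Lemma}

\begin{proof}
Let $\mathcal F$ be the variety of flags in $H$ of the same type as $F_\bullet$, and let $P\subseteq GL(H)$ be the stabilizer of $G_\bullet$. The open substack of $[E/G_\theta]$ on which the first $n-1$ maps are injective and the others are surjective is $[\mathcal F/P]$.

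Let $\cN^-$ be the unipotent radical of the parabolic subgroup opposite to $P$. The stabilizer of $F_\bullet$ in $\cN^-$ consists of the matrices whose off-diagonal part maps $W$ to $W'$ and kills the other spaces. This stabilizer is complementary to $\cN$, so $g\mapsto gF_\bullet$ identifies $\cN$ with $\cN^-F_\bullet$.

The product map $P\times\cN^-\to GL(H)$ is an open immersion, so $P\times\cN^-\to\mathcal F$ is smooth. It factors through a smooth surjection onto $P\times\cN$. Hence $P\times\cN\to\mathcal F$ is smooth. Finally, $G$ lies in $P$, normalizes $\cN$ and fixes $F_\bullet$.
\end{proof}

Let $\cS$ be the union of the images of these morphisms, over all dimension vectors of $Q$. It is open and closed under direct sums.

\begin{Lemma}\label{LEq}
An element $g\in\cN$ equals $g_M$ for some $M\in Y$ if and only if
\begin{enumerate}
\item[{\rm (a)}] $G_i\subseteq gF_{s+1+i}$ for $1\leq i\leq r$;
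\item[{\rm (b)}] $gF_j\subseteq G_{r+1+j}$ for $1\leq j\leq s$;
\item[{\rm (c)}] $\dim(G_{r+1}\cap gF_{s+1})\geq\dim U$.
\end{enumerate}
The map $M\mapsto g_M$ is an isomorphism of $Y$ onto the subvariety so defined.
\end{Lemma}

\begin{proof}
Condition (a) says that all off-diagonal blocks of $g^{-1}$ between vertices of the first path vanish, including the corner, except those at the arrows. Let $-A$ be the sum of the blocks of $g^{-1}$ at these arrows. Condition (b) says the same about $g$ and the second path. Let $-A'$ be the sum of the blocks of $g$ at its arrows.

Assume (a) and (b), and put $g_0:=(1-A)^{-1}(1-A')$. Since $AA'=A'A=0$,
$$
g_0=\sum_{i\geq0}A^i-A',\qquad g_0^{-1}=\sum_{j\geq0}(A')^j-A .
$$
A non-corner block of the inverse of an element of $\cN$ depends only on the non-corner blocks along the same path. So $g$ and $g_0$ agree outside the corner. Write $g=g_0+c$ with $c:U\to V$. Then $g^{-1}=g_0^{-1}-c$. The corners of $g$ and $g^{-1}$ vanish, so
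$$c=-A^{r+1}=(A')^{s+1}.$$

We have $G_{r+1}=U\oplus W$ and $F_{s+1}=U\oplus W'$. For $u\in U$ and $w'\in W'$, the $W'$-component of $g(u+w')$ vanishes if and only if $w'=\sum_{j=1}^s(A')^ju$. In that case the $V$-component is $-cu$. Thus $G_{r+1}\cap gF_{s+1}\cong\ker c$. So (c) holds if and only if $c=0$, that is, if and only if $(A,A')\in Y$ and $g=g_0$.

Conversely, the formulas for $g_0$ and $g_0^{-1}$ show that $g_M$ satisfies (a) and (b) for $M\in Y$, and then (c) holds since $c=0$. The maps $A$ and $A'$ are regular functions of $g_M$.
\end{proof}

The number $\dim(G_i\cap gF_j)$ is the dimension of the kernel of a composition of maps in $M(g)$. So (a), (b) and (c) define a closed union of orbits $Z\subseteq\cS$. By Lemmas~\ref{LTrans} and~\ref{LEq} and base change, $\Phi$ gives a smooth surjection $[Y/G]\to[Z/G_\theta]$ of pure relative dimension.

For every $g\in\cN$, a vector $u+w'$ with $g(u+w')\in U\oplus W$ is determined by $u$. So $\dim(G_{r+1}\cap gF_{s+1})\leq\dim U$. It follows that a direct sum of two elements of $\cS$ lies in $Z$ if and only if both summands do.

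\subsection{Orbits and stabilizers}

\begin{Lemma}\label{LMult}
The multiplicities of the indecomposable summands of $M\in Y$ are $\Z$-linear functions of those of $\Phi(M)$.
\end{Lemma}

\begin{proof}
The dimensions of the spaces of $M$ and the numbers
$$
\nu(i,j):=\dim(G_i\cap g_MF_j)=\dim\big((1-A)G_i\cap(1-A')F_j\big)
$$
are $\Z$-linear functions of the multiplicities of the summands of $\Phi(M)$. We recover $M$ from them.

{\em Type $U$.} Let $0\leq i\leq r$ and $0\leq j\leq s$. Suppose that
$$(1-A)(u+w_1+\dots+w_i)=(1-A')(u'+w'_1+\dots+w'_j).$$
Comparing components, and using $A^{r+1}=0=(A')^{s+1}$, we see that this is equivalent to $u'=u$, $w_l=A^lu$, $w'_l=(A')^lu$ and $A^{i+1}u=0=(A')^{j+1}u$. Hence
$$
\nu(1+i,1+j)=\dim\big(U\cap\ker A^{i+1}\cap\ker(A')^{j+1}\big).
$$
This is the number of summands of type $U$ whose two arms have lengths at most $i$ and at most $j$. Inclusion-exclusion gives the multiplicities of type $U$.

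{\em Type $V$.} The quotient of $H$ by $(1-A)(U\oplus W)+(1-A')(U\oplus W')$ is $V$. The projection is zero on $U$, equals $A^{r+1-l}$ on $W_l$, and equals $(A')^{s+1-l}$ on $W'_l$. So for $0\leq i\leq r$ and $0\leq j\leq s$,
$$
H\big/\big((1-A)G_{r+1+j}+(1-A')F_{s+1+i}\big)\cong V\big/\big(A^{r+1-i}W_i+(A')^{s+1-j}W'_j\big),
$$
where $W_0=W'_0:=0$. The dimension of the left hand side is determined by $\nu(r+1+j,s+1+i)$. The dimension of the right hand side is the number of summands of type $V$ which vanish at $W_i$ and at $W'_j$. Inclusion-exclusion gives the multiplicities of type $V$.

{\em Type $W$.} Let $1\leq j\leq i\leq r$. Since $(A')^{s+1}=0$, the elements of $(1-A')F_{s+1+j}$ with zero $W'$-component form the space $G_{1+j}$. Moreover, $(1-A)(u+w_1+\dots+w_i)$ lies in $G_{1+j}$ if and only if $w_l=A^{l-j}w_j$ for $j<l\leq i$ and $A^{i-j+1}w_j=0$. Hence
$$
\nu(1+i,s+1+j)=\dim G_j+\dim\big(W_j\cap\ker A^{i-j+1}\big).
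$$
These ranks determine, $\Z$-linearly, the multiplicities of the summands of the representation $W_1\to\dots\to W_r$. Subtracting the arms of the summands of types $U$ and $V$, we get the multiplicities of type $W$ on the first path. The second path is symmetric.
\end{proof}

In particular, $\Phi$ is injective on orbits. It remains to check the condition on stabilizers in Lemma~\ref{LSmooth}.

Let $M=\bigoplus_aM_a^{\oplus n_a}$ with distinct indecomposables $M_a$, and let $\mu_{\gamma a}$ be the multiplicity in $\Phi(M_a)$ of the indecomposable of dimension vector $\gamma$. The ring $H^\bullet(B\Aut M)$ is generated by the Chern classes of the tautological bundles $\mathcal V_a$ on the classifying space of $\prod_aGL_{n_a}$. The tautological bundle $\mathcal W_\gamma$ for $\Aut\Phi(M)$ pulls back to $\bigoplus_a\mathcal V_a^{\oplus\mu_{\gamma a}}$.

By Lemma~\ref{LMult}, the matrix $(\mu_{\gamma a})$ has an integral left inverse. So the total Chern class of each $\mathcal V_a$ is a product of integer powers of the pulled back total Chern classes of the $\mathcal W_\gamma$. Therefore $H^\bullet(B\Aut\Phi(M))\to H^\bullet(B\Aut M)$ is surjective. This completes the proof of Proposition~\ref{PSlice}.

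\section{Verification that the families are even}\label{SEven}
In this section we prove Proposition~\ref{PEven}.

\subsection{Directed families}
The resolutions in the next lemma are those of Reineke \cite{Re}.

\begin{Lemma}\label{LDir}
Let $\Gamma$ be acyclic, and let $Y$ be a closed family which is closed under summands. Suppose that the indecomposables in $Y$ are thin and can be listed as $M_1,\dots,M_m$ so that $\Ext^1_\Gamma(M_a,M_b)=0$ for $a\geq b$. Then $Y$ is even, and $Y^\flat$ consists of all orbits.
\end{Lemma}

\begin{proof}
Let $M\in Y$. Write $M=M^{(1)}\oplus\dots\oplus M^{(l)}$ with the indecomposable summands, repetitions included, in the given order. Let $\C^\times$ act on $M^{(a)}$ with weight $a$. The normal space to the orbit at $M$ is $\Ext^1(M,M)$, on which all weights are positive.

Let $T$ be a $\C^\times$-stable complement to the tangent space of the orbit. The slice $M+T$ is transversal to the orbits near $M$, and hence everywhere, since it contracts to $M$. So its preimage $\tilde T$ in $\tilde E_\bj$ is smooth, and $\tilde T$ has the same cohomology as the fibre over $M$. The fixed points in $\tilde T$ are the flags of graded subrepresentations of $M$. There are finitely many, since the $M^{(a)}$ are thin. Every point of $\tilde T$ has a limit, so the Bia{\l}ynicki-Birula decomposition paves $\tilde T$ by affine spaces. Poincar\'e duality now gives (E1).

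Next write $M=\bigoplus_aM_a^{\oplus n_a}$. Let $\bj^a$ list the vertices of $\Gamma$, with tails of arrows before heads, and with exponents given by the dimension vector of $M_a^{\oplus n_a}$. Put $\bj:=\bj^m\cdots\bj^1$. A point of $\tilde E_\bj$ is a representation with a filtration whose subquotients have these dimension vectors, and these subquotients are otherwise arbitrary. The module $M_a^{\oplus n_a}$ is rigid, so on a dense open subset of $\tilde E_\bj$ the subquotients are $M_m^{\oplus n_m},\dots,M_1^{\oplus n_1}$, from the top down. Such a filtration splits.

So $\cL_\bj$ is supported exactly on the closure of the orbit $O$ of $M$, which gives (E3). By (E1), $\cL_\bj$ is a parity complex, so a shift of $E(O)$ is one of its summands. This gives (E2) and the last claim.
\end{proof}

For any quiver of type $A$, the indecomposables are thin, and the Auslander-Reiten quiver provides an ordering as in the lemma. This proves Proposition~\ref{PEven}(i).

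For the family $Y$ of \S\ref{SSPaths}, list the indecomposables of type $U$ first, then those of type $W$, and then those of type $V$. The modules of each type are supported on a full subquiver of type $A$, on which their $\Ext^1$ groups can be computed. So they can be ordered as required.

Let $M$ have type $W$ or $V$, and let $M'$ have type $U$. Then $M$ is supported on the subquiver $Q'$ obtained by deleting the source. This subquiver is closed under successors, so $\Ext^1_Q(M,M')=\Ext^1_{Q'}(M,M'|_{Q'})$. The latter group vanishes, because the two arms of $M'$ are injective over $Q'$.

Dually, let $M$ have type $V$ and let $M'$ have type $W$. The two arms of $M$ are projective over the subquiver obtained by deleting the sink, so $\Ext^1_Q(M,M')=0$. Lemma~\ref{LDir} now proves Proposition~\ref{PEven}(ii).

\subsection{The cyclic quiver}
Every word is a $\Nil(C_e)$-word, so (E3) holds. Consider more generally the variety of flags in $M\in\Nil(C_e)$ with semisimple subquotients of prescribed dimension vectors. The smallest nonzero term of such a flag is a point of a product of Grassmannians of the spaces $\operatorname{soc}_iM$.

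The indecomposables are uniserial, and those with a given socle are totally ordered by inclusion. So a Borel subgroup of $\prod_iGL(\operatorname{soc}_iM)$ lifts to a subgroup of $\Aut M$. Over each of its Schubert cells, the family of quotients of $M$ is therefore trivial. By induction on the length of the flag, the variety of flags is paved by affine spaces. This gives (E1).

Finally, take the flags which have the type of the socle filtration of $M$. The variety of representations with such a flag is smooth and irreducible. In each of these representations, every composition of arrows has rank at most its rank in $M$. These ranks determine a nilpotent representation up to isomorphism. So the orbit $O$ of $M$ is open in the image, and the image is $\bar O$. The direct image of the constant sheaf is a parity complex by the previous paragraph, so a shift of $E(O)$ is one of its summands. This gives (E2), and completes the proof of Proposition~\ref{PEven}.

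\end{document}
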